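# A Stallings theorem for separating sets of polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated group which is coarsely separated by sets of polynomial growth virtually acts, without a fixed point, on a real tree with amenable arc stabilisers. For a large class of groups, including cocompactly cubulated groups and Coxeter groups, such a separation exists if and only if the group virtually splits over a virtually nilpotent subgroup. In general, real trees cannot be replaced by simplicial trees. This answers a question of Bensaid, Genevois and Tessera.

## 1. Introduction

We identify a finitely generated group $G$ with a Cayley graph. Following [BGT1], a family $\mathcal Z$ of subsets *coarsely separates* $G$ if there is $L$ with the following property: for every $D$ there is $Z\in\mathcal Z$ such that at least two components of the complement of the $L$-neighbourhood of $Z$ contain points at distance $\ge D$ from $Z$. The *growth* of $\mathcal Z$ is
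$$V_{\mathcal Z}(r)=\sup_{z\in Z\in\mathcal Z}|Z\cap B(z,r)|.$$

Stallings' theorem says that separation by a finite set comes from a splitting. In [BGT1] it is asked to what extent separation by sets of small growth does too. A precise version appears in [BGT2].

**Question.** Does a finitely generated group coarsely separated by a family of polynomial growth virtually split over a subgroup of polynomial growth?

**Previous results** restrict either the separating set or the group.

- Papasoglu [Pa] treats quasi-lines in finitely presented groups.
- Dunwoody and Swenson [DS] treat virtually polycyclic subgroups of codimension one.
- Margolis [Ma] treats coarse Poincaré duality subspaces, under homological and 3-separation hypotheses.
- Bensaid, Genevois and Tessera treat all families of subexponential growth in hyperbolic groups [BGT2] and in right-angled Artin groups [BGT3].

Our main theorem needs no such restriction.

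**Theorem A.** *Let $G$ be a finitely generated group coarsely separated by $\mathcal Z$. Assume either that $\mathcal Z$ has polynomial growth and $G$ is not virtually nilpotent, or that $\log V_{\mathcal Z}(r)=o(\sqrt r)$ and $G$ has exponential growth. Then $G$ is non-amenable, and at least one of the following holds.*

*(i) $G$ acts isometrically on an $\mathbb R$-tree with unbounded orbits and amenable arc stabilisers.*

*(ii) A subgroup of index at most two maps onto a non-elementary Fuchsian group with amenable kernel.*

Hyperbolic triangle groups show that (ii) is needed.

**Theorem B.** *Let $G$ be a finitely generated group whose amenable subgroups are finitely generated. If $G$ is coarsely separated by a family of polynomial growth, then it virtually splits over an amenable subgroup. If moreover the amenable subgroups have polynomial growth in the metric of $G$, the following are equivalent:*

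1. *$G$ is coarsely separated by a family of polynomial growth;*
2. *$G$ is coarsely separated by a family of growth $\exp(o(\sqrt r))$;*
3. *$G$ virtually splits over a virtually nilpotent subgroup.*

*In particular, (3) is a quasi-isometry invariant among such groups.*

Both hypotheses hold when amenable subgroups are finitely generated, virtually abelian and undistorted. This is well known for hyperbolic groups, Coxeter groups, mapping class groups and cocompactly cubulated groups.

Without a hypothesis on $G$, the answer to the Question is no.

**Theorem C.** *Let $\vartheta\ge1$ be any unbounded non-decreasing function. There is a finitely generated group with property (FA) and no proper subgroup of finite index which is coarsely separated by a set of growth $O(\vartheta)$.*

The method also bounds the separation profile $\mathrm{sep}_G$ of [BST].

**Theorem D.** *Let $G$ be finitely generated.*

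1. *If $G$ is non-amenable and satisfies neither (i) nor (ii), then $\mathrm{sep}_G(n)\ge\exp(c\sqrt{\log n})$ for some $c>0$ and all large $n$.*
2. *If $G$ is infinite and has property (T), then $\mathrm{sep}_G(n)\ge n^c$ for some $c>0$ and all large $n$. Moreover, every coarsely separating family satisfies $\liminf r^{-1}\log V_{\mathcal Z}(r)>0$.*
3. *If $G$ is amenable of exponential growth, it is not coarsely separated by a family of growth $\exp(O(r^\alpha))$ with $\alpha<1$.*

**Limits.** Theorem A does not cover all subexponential growth, so it does not contain the results of [BGT2, BGT3] for their classes of groups. The arc stabilisers are only shown to be amenable. We do not settle the Question for all finitely presented groups.

**Method.** We minimise the size of a cut inside a large ball. At a suitable radius, many translates of a minimiser are almost minimal. Averaging them gives an invariant measure on subsets of the Poisson boundary. These subsets inherit the cactus structure of minimum cuts, found for finite graphs in [DKL] and for end cuts in [EP]. The cactus yields a tree or a circle. Section 6 also uses Plante's construction of invariant measures [Pl], and Section 9 adapts a construction of Minasyan [Mi].

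## 2. From small cuts to an invariant measure

Fix a finite symmetric generating set $S\ni e$. Put $\sigma=|S|$ and $c_0=1/(4\sigma)$, and write $B(r)=B(e,r)$. Let
$$Pf(x)=\sigma^{-1}\sum_{s\in S}f(xs).$$
**In Sections 2–6, $G$ is non-amenable**, so $P$ has norm $\rho<1$ on $\ell^2(G)$.

### The boundary

Let $(\Omega,\nu)$ be the Poisson boundary of $P$ (see [KV]). Subsets of $\Omega$ are taken modulo null sets. Put
$$\mathfrak B=\{C:0<\nu(C)<1\},\qquad \mathfrak B_c=\{C:c\le\nu(C)\le1-c\},$$
with the metric $\nu(C\triangle D)$. We have $\nu(gC)\le\sigma^{|g|}\nu(C)$.

Two sets $C,D$ *cross* if $C\cap D$, $C\setminus D$, $D\setminus C$ and $C^c\cap D^c$ are all non-empty. A family is *nested* if no two members cross. We say that $C$ *splits* $D$ if $D\cap C$ and $D\setminus C$ are non-empty.

The Poisson formula is an order isomorphism from $L^\infty(\Omega)$ onto the bounded harmonic functions. It sends $1_C$ to $h_C(x)=\nu(x^{-1}C)$. On bounded sets it identifies weak-* convergence with pointwise convergence. Weak convergence of indicators to an indicator implies convergence in measure, so $C\mapsto h_C$ embeds $\mathfrak B$ topologically in $[0,1]^G$.

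Put $w_h=\min(h,1-h)$. By martingale convergence, a harmonic $h:G\to[0,1]$ has boundary values in $\{0,1\}$ exactly when $P^kw_h(e)\to0$. For $C\in\mathfrak B$, the function $h_C$ takes values on both sides of $1/2$. Hence **every $C\in\mathfrak B$ has a translate in $\mathfrak B_{2c_0}$**.

A Borel measure $\mu$ on $\mathfrak B$ is *Radon* if it is finite on every $\mathfrak B_c$, $c>0$. An invariant measure is *tempered* if $L^2(\mu)$ is weakly contained in the regular representation. In that case Hulanicki's criterion gives:

$$\text{a subgroup preserving a set of finite positive measure is amenable.}\tag{1}$$

### Cuts

For $A\subset G$, let $\partial A$ be the set of edges with exactly one end in $A$. Let $E_R(A)$ be the number of such edges inside $B(R)$. The function $(P-1)1_A$ is bounded by $1$ and supported on the ends of these edges. Thus $h=P^T1_A$ satisfies
$$\|Ph-h\|_{\ell^2(B(R-T-1))}\le\rho^T\sqrt{2E_R(A)}.\tag{2}$$

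Call $x$ *balanced* for $h$ if $c_0\le h(x)\le1-c_0$. The definition of $P$ gives:
$$\text{if $x$ is not balanced and $|Ph-h|(x)\le c_0$, then $h<\tfrac12$ on $xS$ or $h>\tfrac12$ on $xS$.}\tag{3}$$

For $R\ge T$ put
$$m_T(R)=\min\{E_R(A): e\text{ is balanced for }P^T1_A\}.$$
This is at least $1$ and is non-decreasing in $R$.

**Lemma 2.1.** *Let $q(R)$ be either $V_{\mathcal Z}(3R)$, for a coarsely separating family $\mathcal Z$, or $R\cdot\mathrm{sep}_G(|B(R)|)$. If $T_n\to\infty$, $T_n<R_n$ and $\log q(R_n)=o(T_n)$, then $m_{T_n}(R_n)=O(q(R_n))$.*

*Proof.* We drop the index $n$. In the first case, the definition provides a component $A$ such that $A$ and $A^c$ both contain balls of radius $T$. Every ball of radius $R$ contains $O(q(R))$ edges of $\partial A$. The function $h=P^T1_A$ takes the values $0$ and $1$, and by (2) we have $|Ph-h|\le c_0$ everywhere for large $n$. By (3) some point is balanced. Translate it to $e$.

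In the second case, weight $B(R)$ by the law of the walk at time $T$. While some component has weight above $1/2$, delete at most $\mathrm{sep}_G(|B(R)|)$ vertices to cut it into components of at most half its cardinality. This stops after $O(R)$ steps. The $O(q(R))$ deleted vertices have weight $O(q(R)\rho^T)=o(1)$. So some union $A$ of the remaining components has weight in $[1/4,1/2]$, and $E_R(A)=O(q(R))$. ∎

**Proposition 2.2.** *Suppose that $e$ is balanced for $h_n=P^{T_n}1_{A_n}$, that $T_n\to\infty$, and that*
$$\log E_{2L_n}(A_n)=o(T_n),\qquad T_n=o(L_n).$$
*After passing to a subsequence, there is a non-zero invariant tempered Radon measure $\mu$ on $\mathfrak B$ with the following property. For every $C\in\operatorname{supp}\mu$ there are $x_n\in B(L_n)$ with $h_n(x_n\,\cdot)\to h_C$ pointwise.*

*Proof.* Put $F_n(r)=\sum_{x\in B(r)}w_{h_n}(x)^2$. The function $w_{h_n}$ vanishes outside the $T_n$-neighbourhood of $\partial A_n$, so
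$$c_0^2\le F_n(0)\le F_n(L_n)\le e^{O(T_n)}.$$
Choose $k_n\to\infty$ with $k_nT_n=o(L_n)$. By the pigeonhole principle there is $s_n\in[k_n,L_n-k_n]$ with
$$F_n(s_n+k_n)/F_n(s_n-k_n)\to1.\tag{4}$$

On the locally compact $G$-space $U=[0,1]^G\setminus\{0,1\}^G$, consider the restrictions of
$$\mu_n=F_n(s_n)^{-1}\sum_{x\in B(s_n)}\delta_{h_n(x\,\cdot)}.$$
Every $\varphi\in C_c(U)$ satisfies $|\varphi(h)|\le K\sum_{y\in B(j)}w_h(y)^2$ for some $K,j$. By (4), $\mu_n(\varphi)$ is bounded and $(g\mu_n-\mu_n)(\varphi)\to0$ for each $g$. So a subsequence converges vaguely to an invariant locally finite measure $\mu$. By (2), it is supported on harmonic functions.

Let $W_n$ be the set of balanced points of $B(s_n)$. By (2) and (3),
$$w_{h_n}\le Pw_{h_n}+1_{W_n}+|Ph_n-h_n|\quad\text{on }B(s_n).$$
Taking $\ell^2$-norms gives
$$F_n(s_n)^{1/2}\le\rho F_n(s_n+1)^{1/2}+|W_n|^{1/2}+o(1).$$
Hence the compact set $\{c_0\le h(e)\le1-c_0\}$ has measure at least $(1-\rho)^2$, and $\mu\neq0$. Similarly,
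$$\int(P^kw_h(e))^2\,d\mu\le\liminf_n\rho^{2k}\frac{F_n(s_n+k)}{F_n(s_n)}=\rho^{2k}.$$
So almost every $h$ equals $h_C$ for some $C\in\mathfrak B$, and $\mu$ is a Radon measure on $\mathfrak B$.

For $\varphi\in C_c(U)$ put $\varphi_n(x)=F_n(s_n)^{-1/2}\varphi(h_n(x\,\cdot))1_{B(s_n)}(x)$. By (4),
$$\langle g\varphi,\varphi\rangle_{L^2(\mu)}=\lim_n\sum_x\varphi_n(xg)\overline{\varphi_n(x)}.$$
Thus $\mu$ is tempered. Finally, every neighbourhood of a point of the support has positive $\mu_n$-measure for all large $n$. This gives the points $x_n$. ∎

## 3. Minimum cuts

Sections 3–6 prove the following.

**Theorem 3.1.** *Let $G$ be non-amenable. Suppose there are $R_n,T_n$ such that $\ell_n=\log(2m_{T_n}(R_n))$ satisfies $\ell_n=o(T_n)$ and $\ell_nT_n=o(R_n)$. Then (i) or (ii) holds.*

**Proposition 3.2.** *Under these hypotheses there are a non-zero invariant tempered Radon measure $\mu$ and an invariant family $\mathcal M$ with $\operatorname{supp}\mu\subset\mathcal M\subset\mathfrak B$. Both are preserved by complementation, and*
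$$C,D\in\mathcal M\text{ cross}\ \Longrightarrow\ C\cap D\in\mathcal M\ \text{ and }\ C\triangle D\notin\mathcal M.\tag{5}$$

*Proof.* Choose $L_n$ with $T_n=o(L_n)$ and $\ell_nL_n=o(R_n)$. By the pigeonhole principle there is $r_n\in[R_n/2,R_n-L_n]$ with
$$m_{T_n}(r_n+L_n)/m_{T_n}(r_n-L_n)\to1.$$
Let $A_n$ attain $m_{T_n}(r_n+L_n)$, and put $\kappa_n(A)=E_{r_n}(A)/m_{T_n}(r_n-L_n)$. Then
$$\kappa_n(x^{-1}A_n)\le1+o(1)\quad\text{uniformly for }x\in B(L_n).\tag{6}$$
Apply Proposition 2.2 to obtain a subsequence and a measure $\mu$.

For $C_n\subset G$ and $C\subset\Omega$, write $C_n\to C$ if $\kappa_n(C_n)$ is bounded and $P^{T_n}1_{C_n}\to h_C$ pointwise. This convergence respects Boolean operations. Indeed, let $C_n\to C$ and $D_n\to D$. Every limit point of $P^{T_n}1_{C_n\cap D_n}$ is harmonic by (2), and lies between $\max(0,h_C+h_D-1)$ and $\min(h_C,h_D)$. Its boundary value is therefore $1_{C\cap D}$.

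If $C_n\to C\in\mathfrak B$, then some fixed $x$ is balanced for $P^{T_n}1_{C_n}$ for all large $n$. Translating by $x^{-1}$ shows that
$$\kappa_n(C_n)\ge1\quad\text{for large }n.\tag{7}$$

Let $\mathcal M_0$ be the set of $C\in\mathfrak B$ that admit $C_n\to C$ with $\kappa_n(C_n)\to1$. It is closed under complementation, and it contains $\operatorname{supp}\mu$ by (6) and (7). Suppose $C,D\in\mathcal M_0$ cross. Then (7) and
$$\kappa_n(C_n\cap D_n)+\kappa_n(C_n\cup D_n)\le\kappa_n(C_n)+\kappa_n(D_n)$$
give $C\cap D\in\mathcal M_0$.

Suppose also that $C\triangle D\in\mathcal M_0$, witnessed by $X_n$. Consider the four sets on which $(1_{C_n},1_{D_n},1_{X_n})$ equals $000$, $110$, $101$ and $011$. They converge to the four corners of $C$ and $D$. Any two of these strings differ in two places. Counting edge by edge, the sum of $\kappa_n$ over the four sets is at most $\kappa_n(C_n)+\kappa_n(D_n)+\kappa_n(X_n)$. By (7) this gives $4\le3$, a contradiction.

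So $\mathcal M_0$ satisfies (5). Add to $\mu$ its image under complementation. Let $\mathcal M\subset\mathcal M_0$ be the smallest family containing $\operatorname{supp}\mu$ and closed under complements and intersections of crossing pairs. It is $G$-invariant. ∎

A *wheel* is a cyclically ordered partition of $\Omega$ into finitely many parts, at least four, such that every *interval* belongs to $\mathcal M$. Here an interval is a non-empty proper union of consecutive parts. The four corners of two crossing members of $\mathcal M$ form a wheel.

**Lemma 3.3.** *A union of parts of a wheel lies in $\mathcal M$ only if it is an interval. If $X\in\mathcal M$ crosses an interval, then subdividing the parts by $X$ gives a wheel, with a cyclic order refining the old one.*

*Proof.* Let $Y\in\mathcal M$ be a union of parts which is not an interval. Take consecutive maximal intervals $I\subset Y$, $J\subset Y^c$, $I'\subset Y$. Then $I\cup I'=Y\cap(I\cup J\cup I')$ is either $Y$ or the intersection of a crossing pair, so it lies in $\mathcal M$. But it is the symmetric difference of the crossing intervals $I\cup J$ and $J\cup I'$, contrary to (5).

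For the second assertion we subdivide one part at a time. Suppose $X$ splits a part $Q$ into $Q'=Q\cap X$ and $Q''=Q\setminus X$. Since $X$ crosses an interval, it crosses $Q$. Thus $Q',Q''\in\mathcal M$.

A set which splits two parts crosses both. So we may add to $X$, or remove from it, each other part that it splits, while staying in $\mathcal M$. We can do this so as to obtain $X'=Q'\cup Y\in\mathcal M$, where $Y$ is a union of parts with $\emptyset\ne Y\subsetneq Q^c$. As $X'$ crosses $Q$, both $Y$ and $Y\cup Q$ lie in $\mathcal M$. Hence $Y$ is an interval adjacent to $Q$. Place $Q'$ next to $Y$.

It remains to show that $Q'\cup J\in\mathcal M$ for each interval $J\subsetneq Q^c$ adjacent to $Q$ on that side. If $J\subsetneq Y$, this set is $X'\cap(J\cup Q)$. If $J\supsetneq Y$, it is $X'\cup J$. In both cases the two sets cross. ∎

### The circle of a component

Put $\Sigma=\operatorname{supp}\mu$. A *component* is a connected component $\mathcal C$, with at least one edge, of the crossing graph of $\Sigma$. Crossing is an open condition, so $\mathcal C$ is open in $\Sigma$. It is also closed under complementation. Let $H$ be its stabiliser.

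Choose a countable dense $H$-invariant subset of $\mathcal C$. Its crossing graph is connected, so we can enumerate it in such a way that every member but the first crosses an earlier one. Lemma 3.3 gives a refining sequence of wheels. Realise them compatibly as partitions of $\mathbb S=\mathbb R/\mathbb Z$ into arcs, with length equal to $\nu$-measure.

This embeds the measure algebra generated by $\mathcal C$ in that of $\mathbb S$. Every member of $\mathcal C$ becomes an arc, being a limit of arcs. The atoms of this algebra, which we call *gaps*, become the complementary arcs of the closure of the set of endpoints.

An element $g\in H$ sends each of our wheels to a wheel whose parts are unions of parts of a later one. By Lemma 3.3, it preserves or reverses the cyclic order. It therefore induces a monotone bijection of the division points of our wheels. This bijection is bi-Lipschitz, because $\nu(gC)\le\sigma^{|g|}\nu(C)$. Extend it by continuity, and affinely over the gaps. **Thus $H$ acts on $\mathbb S$ by homeomorphisms, compatibly with its action on $\mathcal C$.**

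There are now three cases: $\Sigma$ is nested, some component is $G$-invariant, or some component is not.

## 4. Nested families

**Lemma 4.1.** *Let $\lambda$ be a non-zero invariant Radon measure on $\mathfrak B$. Put $D(C)=\{x:h_C(x)>1/2\}$ and*
$$d(x,y)=\lambda\{C:D(C)\text{ contains exactly one of }x,y\}.$$
*Then $d$ is a finite, invariant, unbounded pseudometric on $G$. If $\lambda$ is concentrated on a nested family, then $G$ acts on an $\mathbb R$-tree with unbounded orbits, and each arc stabiliser fixes every member of some set of positive $\lambda$-measure.*

*Proof.* If $D(C)$ separates $x$ from a neighbour, then $x^{-1}C\in\mathfrak B_{2c_0}$. So $d$ is finite.

Write $w_C=w_{h_C}$. The probability that $D(C)$ separates $e$ from the position of the walk at time $k$ has a limit, which is at least $w_C(e)$. If $d$ were bounded, Fatou's lemma would give $\int w_C(e)\,d\lambda<\infty$. Now $w_C$ is superharmonic and $P^kw_C(e)\downarrow0$, so $\int P^kw_C(e)\,d\lambda$ would tend to $0$. But by invariance this integral is positive and independent of $k$. Hence $d$ is unbounded.

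Suppose the family is nested. Then the sets $D(C)$ do not cross in $G$. Indeed, inclusion and disjointness are preserved, and if $C\cup C'=\Omega$ with $C'\ne C^c$, then $h_C+h_{C'}>1$ everywhere. So, given four points, at most one of their three partitions into pairs is induced by a set $D(C)$. This gives the four-point condition for $d$. Hence $(G,d)$ spans an $\mathbb R$-tree on which $G$ acts.

Let $K$ fix an arc pointwise. After shrinking it, we may assume it is the subarc $[a,b]$ of a segment $[x,y]\cong[0,d(x,y)]$ with $x,y\in G$. For each $C$ such that $D(C)$ separates $x$ from $y$, let $D^+(C)$ be the side containing $y$. These sides are totally ordered by inclusion. A point $z\in G$ projects to
$$t(z)=\lambda\{C:z\in D^+(C)\}\in[0,d(x,y)].$$
Let $\alpha(C)$ and $\beta(C)$ be the measures of $\{C':D^+(C')\supsetneq D^+(C)\}$ and $\{C':D^+(C')\supseteq D^+(C)\}$. Then $t\ge\beta(C)$ on $D^+(C)$, and $t\le\alpha(C)$ off it.

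Choosing $C$ according to $\lambda$, and then a uniform point of $[\alpha(C),\beta(C)]$, gives Lebesgue measure on $[0,d(x,y)]$. So for a set of $C$ of positive measure, this interval contains some $u\in(a,b)\setminus t(G)$. For these $C$, the set $D^+(C)=\{t>u\}$ is $K$-invariant. By martingale convergence $D(C)$ determines $C$, so $K$ fixes $C$. ∎

If $\Sigma$ is nested, Lemma 4.1 and (1) give conclusion (i).

## 5. An invariant component

A *chord* is a pair of distinct points of $\mathbb S$. Two chords cross if they are linked. A group of homeomorphisms of $\mathbb S$ is a *convergence group* if every sequence in it has a subsequence which converges either uniformly to a homeomorphism, or to a constant, locally uniformly off one point.

**Lemma 5.1.** *Let $m$ be a locally finite measure on chords such that every chord is crossed by a set of positive measure. Then the orientation-preserving homeomorphisms preserving $m$ form a convergence group.*

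*Proof.* Lift a sequence to maps $g_n:\mathbb R\to\mathbb R$ with $g_n(0)\in[0,1)$. By Helly's theorem we may assume that the $g_n$ and their inverses converge pointwise. Let $f=\lim g_n$.

We claim that $f$ has no maximal open interval of constancy $(a,b)$ with $b-a<1$. Suppose it has one, with value $p$. Then $p<f<p+1$ on $(b,a+1)$.

Fix non-degenerate compact intervals $J\subset(a,b)$ and $J'\subset(b,a+1)$. For small $\eta>0$, put
$$\mathcal P=\{(u,v):p-\eta<u<p<v<p+\eta\}.$$
For large $n$, any given compact subset of $\mathcal P$ is sent by $g_n^{-1}$ to chords separating $J$ from $J'$. Those chords form a relatively compact set, so $m(\mathcal P)<\infty$. Together with local finiteness, this shows that for each $c<p+1$,
$$m\{(u,v):p-\theta<u<p<v<c\}\to0\quad\text{as }\theta\to0.\tag{8}$$

Pass to a subsequence with $g_n^{-1}(p)\to q\in[a,b]$. By symmetry we may assume $q>a$. Take a compact set $Q$ of positive measure consisting of chords $(x,y)$ with $a<x<q<y<a+1$. For large $n$ we have $g_nx<p<g_ny<c$ on $Q$, for some fixed $c<p+1$. Moreover $g_nx\to p$ uniformly. So $m(Q)=m(g_nQ)\to0$ by (8), a contradiction. This proves the claim.

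Thus $f$ is either constant on an open interval of length $1$, or strictly increasing. In the second case, the claim applied to the inverses excludes jumps, so $f$ is a homeomorphism. Monotonicity gives the required uniformity in both cases. ∎

Suppose that a component $\mathcal C$ is $G$-invariant. Then it has no gaps. Otherwise, for a gap $a$ of largest measure, the non-constant harmonic function $h_a$ would attain its maximum at $e$. So the endpoints of members of $\mathcal C$ are dense in $\mathbb S$.

Let $m$ be the image of $\mu|_{\mathcal C}$ in the space of chords. Every chord is crossed by a member of $\mathcal C$, since otherwise the members on its two sides would disconnect the crossing graph. By openness it is crossed by a set of positive measure. So Lemma 5.1 applies to the orientation-preserving subgroup $G^+$ of $G$.

Every orientation-preserving convergence group of the circle is topologically conjugate to a subgroup of $\mathrm{PSL}_2(\mathbb R)$. This is [Tu, Ga, CJ] in the discrete case and [Hi] otherwise. We obtain a homomorphism $G^+\to\mathrm{PSL}_2(\mathbb R)$. Its kernel fixes every member of $\mathcal C$, so it is amenable by (1). Its image is therefore non-amenable, and so is discrete or dense.

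Suppose the image is dense. Then $\mathrm{PSL}_2(\mathbb R)$ preserves $m$ and acts strongly continuously on $L^2(m)\subset L^2(\mu)$. A dense subgroup contains pairs arbitrarily close to the identity which freely generate a free group [CG, BG]. Their lifts to $G^+$ are free pairs moving a fixed unit vector arbitrarily little. This contradicts Kesten's spectral gap for the free group, because $\mu$ is tempered. So the image is discrete, and (ii) holds.

## 6. A component that is not invariant

Suppose that a component is not $G$-invariant. In this section we consider only its translates. Let $\Sigma'$ be their union and $\mathcal G$ the set of all their gaps. We construct a new invariant measure on the closure of $\mathcal G$.

### The gaps are nested

Let $X\in\mathfrak B$ cross no member of a component $\mathcal C$. Then each $C\in\mathcal C$ splits exactly one of $X$ and $X^c$. A member splitting $X$ cannot cross a member splitting $X^c$. By connectedness, one of $X,X^c$ is split by no member, so it lies in a gap of $\mathcal C$.

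Apply this to the members of a second component $\mathcal C'$. Crossing members give the same gap. So one gap $a$ of $\mathcal C$ contains a side of every member of $\mathcal C'$. Then $a^c$ lies in a gap $a'$ of $\mathcal C'$. If $b\neq a$ and $b'\ne a'$ are gaps of $\mathcal C$ and $\mathcal C'$ respectively, then
$$a\cup a'=\Omega,\qquad b\subsetneq a',\qquad b'\subsetneq a,\qquad b\cap b'=\emptyset.\tag{9}$$
The inclusions are strict because a wheel has at least four parts.

Thus $\mathcal G$ is non-empty and nested, each gap determines its component, and no gap crosses a member of $\Sigma'$. The closure $\overline{\mathcal G}$ in $\mathfrak B$ is also nested and crosses nothing in $\Sigma'$.

By Ramsey's theorem, every sequence in $\overline{\mathcal G}\cap\mathfrak B_c$ has a monotone subsequence, since infinitely many of its members cannot be pairwise disjoint or have pairwise disjoint complements. So $\overline{\mathcal G}\cap\mathfrak B_c$ is compact. Two of its members at distance less than $2c$ are comparable by inclusion.

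For $X\subset Y$ in $\overline{\mathcal G}$, put
$$\delta(X,Y)=\mu\{C\in\Sigma':X\subset C\subset Y\}.$$
This is finite and invariant. It is additive along chains, because members of $\overline{\mathcal G}$ neither cross nor equal members of $\Sigma'$.

It is also positive for two distinct comparable gaps. By (9), such a pair has the form $b\subset a'$. The members of $\mathcal C$ containing $b$ and disjoint from $a$ form a non-empty open subset of $\Sigma$, and they lie between $b$ and $a'$.

**Lemma 6.1.** *There is a non-zero invariant Radon measure $\lambda$ on $\overline{\mathcal G}$.*

*Proof.* Partition the non-empty set $\mathcal T=\mathcal G\cap\mathfrak B_{c_0}$ into finitely many chains. Using $\delta$, embed each chain in $\mathbb R$. In these coordinates, each $g\in G$ induces partial translations between the chains.

Given $k$, join $b,b'\in\mathcal T$ when $b'\in B(2k)b$. Only finitely many translations occur, so this graph has polynomial growth. Hence some finite non-empty $\Phi_k\subset\mathcal T$ satisfies
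$$|B(2k)\Phi_k\cap\mathcal T|\le(1+1/k)|\Phi_k|.$$
Let $\lambda_k$ be counting measure on $B(k)\Phi_k$, divided by $|\Phi_k|$.

Let $Q\subset\overline{\mathcal G}$ be compact. There is $j$ such that every member of $Q$ is moved into $\mathfrak B_{c_0}$ by an element of $B(j)$. For $k\ge j+|g|$, the set $Q\cap B(k+|g|)\Phi_k$ has at most $2|B(j)||\Phi_k|$ elements. At most $|B(j)||\Phi_k|/k$ of them lie outside $B(j)\Phi_k$. Therefore $\lambda_k(Q)$ is bounded and $|g\lambda_k-\lambda_k|(Q)\to0$. Since $\lambda_k(\mathfrak B_{c_0})\ge1$, any vague limit will do. ∎

By Lemma 4.1, the next lemma gives (i) and completes the proof of Theorem 3.1.

**Lemma 6.2.** *Every $X\in\overline{\mathcal G}$ has amenable stabiliser.*

*Proof.* Suppose first that $X$ is not a gap. Then it is the limit of a strictly monotone sequence of gaps $b_j$. Let $g$ fix $X$. For large $j$, the gaps $b_j$ and $gb_j$ are comparable, lie on the same side of $X$, and are at the same $\delta$-distance from it. So they are equal. Thus every finitely generated subgroup of the stabiliser fixes $b_j$ and $b_{j+1}$ for some $j$. It preserves the set of members of $\Sigma'$ between them, and so is amenable by (1).

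Now let $X$ be a gap of $\mathcal C$. Its stabiliser preserves $\mathcal C$. A subgroup $K$ of index at most two acts by increasing homeomorphisms on the open arc $I=\mathbb S\setminus\overline X$. Let $\mathcal D$ be the set of members of $\mathcal C$ disjoint from $X$, viewed as proper open subintervals of $I$. They cover $I$. Otherwise, by connectedness, they would all lie on one side of an uncovered point, and the gap would be larger.

Define
$$f(C)=\mu\{C'\in\mathcal D:C'\supsetneq C\}<\infty,\qquad \mathcal D_t=\{C\in\mathcal D:f(C)<t\}.$$
The sets $\mathcal D_t$ are $K$-invariant. We need two facts about them.

*(a) For every compact $J\subset I$ there is $t>0$ with $\mu\{C\in\mathcal D_t:\overline C\cap J\ne\emptyset\}<\infty$.*

Cover $J$ by finitely many open intervals, each contained in all members of a subset of $\mathcal D$ of positive measure. Let $t$ be the least of these measures. If $C$ is short enough and $\overline C$ meets $J$, then $f(C)\ge t$. So the set in (a) lies in some $\mathfrak B_c$.

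*(b) For all $p\in I$ and $t>0$, we have $\mu\{C\in\mathcal D_t:p\in C\}>0$.*

Otherwise the essential infimum $t_0$ of $f$ on $\{C\ni p\}$ is positive. Choose $C\ni p$ with $t_0\le f(C)<2t_0$, and put $\mathcal U=\{C'\in\mathcal D:C'\supsetneq C\}$. Strict inclusion is antisymmetric, so
$$t_0\,\mu(\mathcal U)\le\int_{\mathcal U}f\,d\mu\le\tfrac12\mu(\mathcal U)^2<t_0\,\mu(\mathcal U).$$
This is absurd.

By (a), (b) and (1), the stabiliser in $K$ of any point of $I$ is amenable. Let $K_0\le K$ be finitely generated with no fixed point in $I$. Then the $K_0$-translates of the interior of some compact interval $J$ cover $I$. Take $t$ as in (a), and push $\mu|_{\mathcal D_t}$ to the endpoints lying in $I$. By (a) and (b), this gives a non-zero, locally finite, $K_0$-invariant measure on $I$.

The associated translation number is a homomorphism $K_0\to\mathbb R$. Its kernel fixes the support of the measure pointwise, so it is amenable. Hence $K_0$ is amenable, and so is $K$. ∎

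## 7. Small cuts force non-amenability

From now on $G$ is any finitely generated group.

**Proposition 7.1.** *For each $\alpha\in(0,1)$ there is $K$ with the following property. Let $A\subset G$, $u\in G$ and $\ell\ge1$ satisfy $B(\ell)\cap A=\emptyset$ and $uB(\ell)\subset A$. Put $L=2\ell+|u|$. Suppose that every ball of radius $r$ contains at most $V(r)$ ends of edges of $\partial A$, and that $v\ge1$ satisfies*
$$(tL+1)V(2tL)\le\exp(vt^\alpha)\quad\text{for all integers }t\ge1.$$
*If $\log|B(\ell)|\ge Kv$, then $G$ is non-amenable.*

*Proof.* Implied constants depend only on $\alpha$. Fixing a geodesic from $e$ to $x$ shows that
$$\text{for }x\in B(tL),\quad \#\{y\in B(tL):A\text{ separates }y\text{ from }yx\}\le\exp(vt^\alpha).\tag{10}$$

Let $X_i=g_iu^{\varepsilon_i}g_i'$, where $g_i,g_i'\in B(\ell)$ and $\varepsilon_i=\pm1$ are uniform and independent. Put $Z_n=X_1\cdots X_n$, and let $N_n$ be the $\ell^2$-norm of its law. We prove by induction that
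$$N_n\le e^{-\psi(n)},\qquad\psi(t)=t+\Lambda t^\alpha,$$
where $\Lambda$ is a large multiple of $v$. The walk is symmetric, so Kesten's criterion then finishes the proof. Since $N_n\le|B(\ell)|^{-1/2}$ for $n\geq1$, taking $K$ large handles all $n\le n_0(\alpha)$.

*Pivots and returns.* Put $z_i=Z_{i-1}g_i$ if $\varepsilon_i=1$, and $z_i=Z_{i-1}g_iu^{-1}$ otherwise. Then $z_iA$ separates $Z_{i-1}$ from $Z_i$. Call $i\in[1,n]$ a *pivot* if $z_iA$ separates $e$ from $Z_n$. Call a pair $(i,j)$ with $j\ne i$ a *return* if $z_iA$ separates $Z_{j-1}$ from $Z_j$. Its *span* is the interval $[a,b]$ with ends $i$ and $j$. Every non-pivot is an end of a span.

Being a return depends only on the steps in the span. Apply (10) with $y=z_i^{-1}Z_{j-1}$ and $x=X_j$. Given all other variables, a return confines each of the following to $\exp(O(v)(b-a)^\alpha)$ values:

- the product of any block of consecutive steps strictly inside the span;
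- the single variable $g'_{b-1}$ if $i<j$, or $g_b$ if $j<i$.

*Splitting at pivots.* Fix $0\le i\le n/2<i'\le n+1$. Consider the event that $i$ is the last pivot up to time $n/2$ and $i'$ is the first one after it. We use $0$ and $n+1$ when there is none. Let $f(x)$ be the probability that this event occurs and $Z_n=x$. Let $\beta$ bound the conditional probability, given the steps outside $(i,i')$, that $(i,i')$ contains no pivot.

Put $U=Z_{i-1}g_i$ and $U'=g'_{i'}X_{i'+1}\cdots X_n$, each replaced by $e$ if its pivot is absent. They are independent. By (10), on our event the value of $Z_n$ leaves $\exp(O(v)n^\alpha)$ possibilities for $(U,U')$. Also, the event occurs with $(U,U')=(y,y')$ with probability at most $\beta\,\mathbb P(U=y)\,\mathbb P(U'=y')$. Cauchy–Schwarz gives
$$\|f\|_2\le\exp(O(v)n^\alpha)\,\beta\,N_{i-1}N_{n-i'},\tag{11}$$
where $N_0=N_{-1}=1$.

*Bounding $\beta$.* Put $b_0=i$. As long as $b_{k-1}+5\le i'$, choose a return whose span contains $b_{k-1}+2$ and has the largest possible right end $b$. Put $b_k=\min(b,i')$ and $\Delta_k=b_k-b_{k-1}\ge2$. By maximality, the $k$th span has length at most $\Delta_{k-1}+\Delta_k$, except possibly for the first and last spans.

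If $\Delta_k\ge5$, use the block of steps $b_{k-1}+3,\dots,b_k-1$. Cut it into two *pieces*, of lengths $t,t'\in[1,n/2]$. By Cauchy–Schwarz and induction, its product takes each value with probability at most $e^{-\psi(t)-\psi(t')}$. If $\Delta_k\le4$, then $b_k=b<i'$, and we use the single variable instead. It satisfies the same bound with two pieces $t=t'=1$. In both cases $\Delta_k\le t+t'+3$.

The variables used at stage $k$ affect none of the earlier returns. So, for prescribed returns, these probability bounds multiply. For a given sequence $(\Delta_k)$, the choices of returns and the sizes of the confining sets contribute a factor $\exp(O(v)(n^\alpha+\sum\Delta_k^\alpha))$. A factor of the same form lets us replace the sum over sequences by a maximum, since $\sum_{\Delta\ge2}e^{-C\Delta^\alpha}\le1/2$ for large $C$.

*Conclusion.* Count $i-1$ and $n-i'$ as pieces when they are positive, and sum (11) over $i,i'$. For some list of pieces $t_j\in[1,n/2]$ we obtain, with $\Theta=\sum t_j^\alpha$,
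$$\log N_n\le O(v)(n^\alpha+\Theta)-\sum t_j-\Lambda\Theta,\qquad n\le5+\sum(t_j+2).$$
The second inequality gives $n-5\le((n/2)^{1-\alpha}+2)\Theta$. So $\Theta\ge2^{(1-\alpha)/2}n^\alpha$ for $n>n_0(\alpha)$. Therefore
$$\log N_n\le-n-(\Lambda-O(v))\Theta\le-\psi(n)$$
when $\Lambda/v$ is large enough. ∎

**Corollary 7.2.** *Let $\mathcal Z$ coarsely separate $G$. Then $G$ is non-amenable in each of these cases:*

- *$G$ has exponential growth and $\log V_{\mathcal Z}(r)=O(r^\alpha)$ for some $\alpha<1$;*
- *$G$ is not virtually nilpotent and $\mathcal Z$ has polynomial growth.*

*Proof.* For each $\ell$ there is a set $A$ such that $A$ and $A^c$ both contain balls of radius $\ell$, and for which we may take $V(r)=CV_{\mathcal Z}(2r+C)$, with $C$ independent of $\ell$. Suppose that
$$|B(r)|>|B(\ell)|\,V(r+\ell).\tag{12}$$
Then every point is within $r$ of the centre of an $\ell$-ball lying in $A$ or in $A^c$. Both kinds of centre occur, so two of opposite kinds are within $2r+1$ of each other. After translating $A$, we may take $|u|\le2r+1$ in Proposition 7.1.

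In the first case, (12) holds with $r=2\ell$ for large $\ell$. We may take $v=O(\ell^\alpha)=o(\log|B(\ell)|)$.

In the second case, $\theta(\ell)=\log|B(\ell)|/\log\ell$ tends to infinity, by Gromov's theorem in the form given in [DW]. So (12) holds with $r=\ell^2$ for infinitely many $\ell$, since otherwise $\theta(\ell^2)\le\theta(\ell)/2+O(1)$ for all large $\ell$. We may take $\alpha=1/2$ and $v=O(\log\ell)=o(\log|B(\ell)|)$. ∎

## 8. Proofs of Theorems A, B and D

**Theorem A.** Corollary 7.2 shows that $G$ is non-amenable. Apply Lemma 2.1 with $R_n=n$ and $T_n=\lfloor\sqrt n\rfloor$, and then Theorem 3.1. ∎

**Theorem B.** An infinite virtually nilpotent group virtually maps onto $\mathbb Z$, so it virtually splits. In case (ii), a subgroup of finite index maps onto a free group or a closed surface group with amenable kernel. So it splits over an amenable subgroup.

In case (i) we pass to the minimal subtree and use the following result of Guirardel [Gu, Main Theorem and its corollary]. Consider a non-trivial minimal action of a finitely generated group on an $\mathbb R$-tree. Suppose that arc stabilisers are finitely generated, satisfy the ascending chain condition, and are not properly contained in conjugates of themselves. Then the tree is a line, or the group splits over a subgroup which is (arc stabiliser)-by-cyclic.

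These hypotheses hold here. Indeed, the union of an ascending chain of amenable subgroups is amenable, hence finitely generated. The tree is not a line, because $G$ is non-amenable. This proves the first assertion.

Under the additional hypothesis, amenable subgroups are virtually nilpotent by Gromov's theorem. So $G$ is virtually nilpotent or has exponential growth, and the same argument gives (2)⇒(3). The edge group of a non-trivial splitting coarsely separates, which gives (3)⇒(1). Finally, (1)⇒(2) is trivial. ∎

**Theorem D.** Part (3) is in Corollary 7.2. In the other parts $G$ is non-amenable, so $\log|B(R)|\asymp R$. Let $q$ be as in Lemma 2.1.

If the bound in (1) fails, then $\log q(R_n)=o(\sqrt{R_n})$ along a sequence. Lemma 2.1 and Theorem 3.1 apply with $T_n=\lfloor\sqrt{R_n}\rfloor$.

If a bound in (2) fails, then $\log q(R_n)=o(R_n)$ along a sequence. Choose $T_n\to\infty$ with $\log q(R_n)=o(T_n)$ and $T_n=o(R_n)$. Lemma 2.1 and Proposition 2.2, with $L_n=\lfloor R_n/2\rfloor$, give a non-zero invariant Radon measure. The pseudometric of Lemma 4.1 is then an unbounded invariant kernel of conditionally negative type. This contradicts property (T). ∎

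## 9. Proof of Theorem C

We use the limit of amalgams from [Mi], which builds on Dunwoody's folding sequences. The new point is to choose the folds so that the cuts stay sparse.

Let $M$ be Thompson's group $V$, acting on $\{0,1\}^{\mathbb N}$ by prefix replacements. It is finitely generated, infinite and simple, and it has property (FA) [Fa]. We identify a finite word with its cone. Call a subgroup *standard* if it is conjugate to the group $\mathrm{Sym}(\mathcal P)$ of permutations of a partition $\mathcal P$ into at least three cones.

**Lemma 9.1.** *For every standard $F$ there is $N$ with the following property. For every finite $Y\subset M\setminus F$ there are a standard $F'\supset F$ of order $N$, disjoint from $Y$, and an element $a$ centralising $F$, such that $M=\langle F',aF'a^{-1}\rangle$.*

*Proof.* We may assume $F=\mathrm{Sym}\{u_1,\dots,u_n\}$. The diagonal copy $\Delta$ of $M$, acting by $u_i\xi\mapsto u_i\,g(\xi)$, centralises $F$. Put
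$$F'=\mathrm{Sym}\{u_i00,\ u_i010,\ u_i011,\ u_i1\}_{i\le n}.$$
Choose $a\in\Delta$ with
$$aF'a^{-1}=\mathrm{Sym}\{u_i000,\ u_i001,\ u_i01,\ u_i1\}_{i\le n}.$$
Let $H$ be the group they generate. Call a cone $w\subset u_i$ *good* if $H$ contains the swap $(w,u_j1)$ for all $j\ne i$. The cones of both partitions are good.

If $w\subset u_i$ is good and $i,j,k$ are distinct, then $(w,u_k00)\in H$. Conjugating $(u_k000,u_j1)$ and $(u_k001,u_j1)$ by it shows that $w0$ and $w1$ are good. So all small cones are good, and $H$ contains all swaps of small disjoint cones. These generate a non-trivial normal subgroup, so $H=M$.

An element of $F'$ centralising $\Delta$ preserves the supports of elements of $\Delta$ and commutes with the diagonal swaps. So it lies in $F$. As $\Delta$ has no proper subgroup of finite index, each element of $F'\setminus F$ has infinitely many $\Delta$-conjugates. By B. H. Neumann's covering lemma, some $\Delta$-conjugate of $F'$ misses $Y$. Conjugate $F'$ and $a$ accordingly. ∎

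**The group.** Starting from a standard $F_0$, we shall choose pairs $(F_i,a_i)$ by applying the lemma to $F_{i-1}$. Let $\Gamma_i=M*_{F_i}\overline M$ be the double of $M$ along $F_i$. Define
$$\phi_i:\Gamma_{i-1}\to\Gamma_i,\qquad g\mapsto g,\quad \bar g\mapsto\bar a_i\,g\,\bar a_i^{-1}\quad(g\in M).$$
By the lemma, $\phi_i$ is well defined and surjective. Let $\Gamma$ be the direct limit. In all these groups we use the image of a finite symmetric generating set $S\subset M\cup\overline M$ of $\Gamma_0$.

Let $M_i$ be the image in $\Gamma$ of $\overline M\le\Gamma_i$. Then $\Gamma=\langle M,M_i\rangle$, so $\Gamma$ has no non-trivial finite quotient.

Suppose $\Gamma$ acts on a simplicial tree, and let $d_i$ be the distance between $\mathrm{Fix}(M)$ and $\mathrm{Fix}(M_i)$. Applying $\bar a_i$ shows that $d_i$ is also the distance between $\mathrm{Fix}(M_{i-1})$ and $\mathrm{Fix}(M_i)$. The group $M_i$ is generated by its intersections with $M$ and $M_{i-1}$. So it fixes the median of any three points fixed by $M$, $M_{i-1}$ and $M_i$ respectively. Hence $d_{i-1}\ge2d_i$. Eventually $d_i=0$, and $\Gamma$ has a fixed point. Thus $\Gamma$ has property (FA).

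**The cut.** Let $\mathsf T_i$ be the Bass–Serre tree of $\Gamma_i$, and let $o$ be the vertex fixed by $M$. There is a $\phi_i$-equivariant map $f_i:\mathsf T_{i-1}\to\mathsf T_i$ sending the base edge to the path $[o,\bar a_io]$ of length two. Two edges at a vertex, differing by $g$ or $\bar g$ with $g\in M\setminus F_{i-1}$, are folded only if $g\in F_i$. So by Lemma 9.1 we can make $f_i$ injective on any prescribed finite subtree.

A *half-space* of $\Gamma_i$ is the preimage of a half-tree under $g\mapsto go$. Both it and its complement contain arbitrarily large balls. Generators move $o$ by at most $2^{i+1}$, so its boundary edges have at most
$$n_i=2^{i+2}|S||F_i|$$
ends. The number $n_i$ is known before $F_i$ is chosen.

Start with any half-space $A_0$. Given $A_{i-1}$, choose $r_i>r_{i-1}$ so that $\vartheta(r_i)\ge n_i$ and so that $B(r_i)$ contains balls of radius $i$ in both $A_{i-1}$ and its complement. Choose $F_i$ so that $f_i$ embeds the convex hull of $B(2r_i)o$. As $\phi_i$ is injective on $M$, it is then injective on $B(2r_i)$.

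By equivariance, on each ball of radius $2r_i$, every half-space of $\Gamma_i$ is trivial or is a copy of a half-space of $\Gamma_{i-1}$. By induction, its boundary edges have at most $n_0\vartheta(r)$ ends in any ball of radius $r$. Indeed, the bound is inherited for $r\le r_i$, and follows from $n_i\le\vartheta(r_i)$ for larger $r$. We can also choose a half-space $A_i$ that agrees with $A_{i-1}$ on $B(r_i)$.

The sets $A_i$ converge to a set $A\subset\Gamma$ obeying the same bound. Both $A$ and $A^c$ contain arbitrarily large balls. So the ends of the edges of $\partial A$ form a coarsely separating set of growth $O(\vartheta)$. ∎
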